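# On sources and linking of log canonical centers in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that log canonical centers have well-defined sources, in every dimension, over any perfect field of characteristic $p>0$. We also prove that the minimal log canonical centers of a log Calabi–Yau pair are $\mathbb P^1$-linked, and that the non-klt locus of a log canonical pair with relatively nef anti-log canonical divisor meets each fiber in at most two connected components. Neither resolution of singularities nor the minimal model program is assumed. The main step uses the Cartier operator to make any two log canonical places cross transversally in a two-parameter degeneration.

## 1. Introduction

Much of birational geometry proceeds by induction along log canonical (lc) centers. The induction works because the deepest strata over a given center all look alike. By a theorem of Kollár [Kol], they are crepant birational to one another, and their common class is called the *source* of the center. His proof uses resolution, vanishing theorems, and the minimal model program (MMP). In characteristic $p$, the vanishing theorems are false and the other two tools are open in general.

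One could try to work instead with Schwede's centers of $F$-purity [Sch]. However, Carvajal-Rojas and Fayolle [CF] showed that these are sensitive to wild ramification, and this does destroy their linking (Example 6.3). Does Kollár's theorem survive for lc centers themselves? We show that it does, for all $p$ and in all dimensions. Here is the simplest case.

**Main Theorem** (Smooth version). *Let $X$ be a smooth projective variety in characteristic $p$, and let $D\neq0$ be a reduced simple normal crossing (snc) divisor with $K_X+D\sim_{\mathbb Q}0$. Then:*

- *(a) The minimal strata of $D$ are birational to one another.*
- *(b) The dual complex of $D$ is a connected pseudomanifold with boundary, or consists of two points.*
- *(c) In the latter case, $X$ is birational to some $Z\times\mathbb P^1$, with $D$ corresponding to $Z\times\{0,\infty\}$.*

**Convention.** We work over a perfect field $k$ of characteristic $p>0$, and $q=p^e$. Function fields are finitely generated over $k$, and differential forms are taken over $k$. Valuations are real-valued and trivial on $k$; the trivial valuation is allowed. A divisorial valuation is *normalized* if its value group is $\mathbb Z$. Boundaries have rational coefficients. A *contraction* is a projective morphism $f\colon X\to S$ of normal varieties with $f_*\mathcal O_X=\mathcal O_S$, possibly the identity. For an lc pair, $\operatorname{Nklt}(X,\Delta)$ is the union of its lc centers.

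### 1.1. Background

In characteristic zero, the birationality of minimal lc centers goes back to Kollár–Kovács [KK], and Kollár [Kol] refined it to $\mathbb P^1$-linking. The bound of two connected components when $-(K_X+\Delta)$ is nef was studied by Hacon–Han [HH] and established by Birkar [Bir] and Filipazzi–Svaldi [FS]. Nicaise–Xu [NX] deduced from linking that the essential skeleton of a Calabi–Yau degeneration is a pseudomanifold.

In characteristic $p$, the results known to us stop at dimension three. For threefolds with $p>5$, Filipazzi–Waldron [FW] proved connectedness and linking, Posva [Pos] constructed sources, and Arvidsson–Posva [AP] proved normality of minimal lc centers. These works rely on the threefold MMP. In general, minimal lc centers need not be normal [CT].

### 1.2. Overview of the paper

Our main result is the following. Sources and links are defined in Section 5.

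**Main Theorem** (Theorems 5.3, 5.5, 5.7 and Corollary 5.6). *Let $f\colon X\to S$ be a contraction, $(X,\Delta)$ an lc pair with $-(K_X+\Delta)$ nef over $S$, and $s\in S$ a point.*

- *(a) $\operatorname{Nklt}(X,\Delta)\cap f^{-1}(s)$ has at most two connected components. If it has two, then $(X,\Delta)$ is birationally a $\mathbb P^1$-link, étale locally at $s$.*

*Suppose moreover that $K_X+\Delta\sim_{\mathbb Q,S}0$ and that $s$ is the generic point of the image of an lc center.*

- *(b) There is a source over $s$, and it is unique up to crepant birational equivalence. The separable closure of $\kappa(s)$ in its function field is Galois over $\kappa(s)$.*
- *(c) On any projective crepant model that is snc at the generic points of its lc centers (e.g. a dlt model or a log resolution), the minimal lc centers over $s$ are $\mathbb P^1$-linked and represent the source.*

Parts (a) and (b) need no special model. As applications, essential skeleta in characteristic $p$ are pseudomanifolds (Corollary 5.8), intersections of lc centers are unions of lc centers (Corollary 6.1), and minimal lc centers of $F$-pure pairs are normal (Corollary 6.2). All of this follows from one geometric statement.

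**Theorem A** (Theorem 4.8). *In the setting of part (a), let $v_0,v_1$ be normalized lc places whose centers meet $f^{-1}(s)$. Extend them to $X\times\mathbb A^2$ with weights $(1,0)$ and $(0,1)$. After multiplying by a torus, the two resulting divisors cross transversally on some birational model.*

We look for the crossing point in the Rees algebra of the filtrations by $v_0$ and $v_1$. Such algebras come from K-stability [ABHX], and Blum–Liu [BL] apply them to lc places in characteristic zero using the MMP. Ours need not be noetherian. In Section 3, we show that the Cartier operator still forces its central fiber to have a generically reduced component of the expected dimension. This requires log canonicity along all real valuations, which we prove in Section 2. Section 4 establishes Theorem A, and Sections 5 and 6 draw the consequences.

Several ingredients have precedents. Our order of a form is a version of Temkin's Kähler seminorm [Tem]; compare Canton's log discrepancies [Can]. Inequality (3.1.1) is in the spirit of the Lipman–Sathaye Jacobian theorem [LS]. The finiteness argument that ends Section 3 is that of Datta–Smith [DS]. The proofs of Corollary 5.6 and Theorem 5.7 adapt those in [Kol].

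## 2. Criteria for Log Canonicity

Let $K$ be a function field of transcendence degree $n$, and let $\omega\ne0$ be an $n$-form on $K$. For a $p$-basis (equivalently, separating transcendence basis) $x=(x_1,\dots,x_n)$, write $\operatorname{dlog}x=\bigwedge_i dx_i/x_i$.

**Definition 2.1** (Order of a form). For a valuation $w$ of $K$, set
$$o_w(\omega):=\sup_x\, w(\omega/\operatorname{dlog}x)\in\mathbb R\cup\{\infty\}.$$
For a pluriform $\eta=\omega^r/h$, set $o_w(\eta):=r\,o_w(\omega)-w(h)$.

If $w$ is trivial, then $o_w(\omega)=0$. If $w=\operatorname{ord}_E$, then $o_w(\omega)=\operatorname{ord}_E(\omega)+1$, since every $\operatorname{dlog}x$ has at most a simple pole along $E$ and some has a pole. In both cases the supremum is attained.

The Cartier operator $C$ on top forms is $p^{-1}$-linear, fixes every $\operatorname{dlog}x$, and commutes with residues. For divisorial $v$ it satisfies
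$$o_v(C\omega)\ge o_v(\omega)/p.\tag{2.1.1}$$
We write $\phi_\omega(f):=C(f\omega)/\omega$.

**Lemma 2.2** (Almost orthogonality). *Suppose that $w(\omega/\operatorname{dlog}x)\ge o_w(\omega)-\varepsilon$ with $\varepsilon\geq0$. Expand $f\in K$ as $f=\sum_{0\le\alpha_i<q}f_\alpha^qx^\alpha$. Then $w(f_\alpha^qx^\alpha)\ge w(f)-nq\varepsilon$ for all $\alpha$.*

*Proof.* Let $\partial_i=x_i\,\partial/\partial x_i$. If $\partial_ig\neq0$, then replacing $x_i$ by $g$ multiplies $\operatorname{dlog}x$ by $\partial_ig/g$. Hence $w(\partial_ig)\ge w(g)-\varepsilon$ for all $g$.

The operator $\prod_i(1-\partial_i^{p-1})$ is the projection onto $K^p$ along the other monomials. Let $\psi$ be its $p$-th root. Then $p\,w(\psi g)\ge w(g)-n(p-1)\varepsilon$, and iterating gives $w(\psi^eg)\ge w(g)/q-n\varepsilon$. Finally, $f_\alpha=\psi^e(x^{-\alpha}f)$. ∎

For a lattice $M$, let $K(M)$ be the fraction field of $K[M]=\bigoplus_\mu KT^\mu$, and let $\operatorname{dlog}M$ be the wedge of the $\operatorname{dlog}T^\mu$ over a basis. A valuation $W$ of $K(M)$ is a *Gauss extension* if $W(\sum f_\mu T^\mu)=\min W(f_\mu T^\mu)$. We call $(K(M),\eta\wedge(\operatorname{dlog}M)^r)$ the product of $(K,\eta)$ with a torus.

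From now on $r$ is even, so that signs disappear. If $v$ is normalized divisorial and $o_v(\eta)=0$, then $\eta$ has a Poincaré residue $\operatorname{Res}_v\eta$ on $\kappa(v)$. We use the same notation for multiples of $v$. For the trivial valuation, the residue is $\eta$ itself.

**Lemma 2.3** (Products with tori). *Let $W$ be a valuation of $K(M)$ and $w=W|_K$.*

- *(a) $o_W(\omega\wedge\operatorname{dlog}M)\ge o_w(\omega)$.*
- *(b) If $W$ is divisorial, equality holds if and only if $W$ is a Gauss extension. If in that case $o_w(\eta)=0$, then the residue of $\eta\wedge(\operatorname{dlog}M)^r$ along $W$ is the product of $(\kappa(w),\operatorname{Res}_w\eta)$ with a torus.*

*Proof.* For (a), use $p$-bases of the form $(x,T)$.

In (b), $w$ is trivial or divisorial by Abhyankar's inequality. If equality holds, then Lemma 2.2 applies to some $(x,T)$ with $\varepsilon=0$. Taking $q$ large enough to separate the exponents of a Laurent polynomial shows that $W$ is Gauss.

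Conversely, let $W$ be Gauss. Consider the group generated by the $T^\mu$ and, if $w$ is nontrivial, a uniformizer of $w$. It has a basis $u_0,\dots,u_j$ such that $u_0$ is a uniformizer of $W$ and the other $u_i$ are units. Then $\kappa(W)=\kappa(w)(u_1,\dots,u_j)$. The change of basis only changes the wedge of the logarithmic differentials by a sign, which gives both claims. ∎

**Theorem 2.4** (Valuative criterion). *Let $A\subset K$ be a finitely generated $k$-algebra and $\eta$ a pluriform. Suppose that a valuation $w\geq0$ on $A$ has $o_w(\eta)<0$. Then there is a divisorial valuation $w'$, with the same center on $A$, such that $o_{w'}(\eta)<0$.*

*Proof.* Write $\eta=\omega^r/h$. Choose $\delta>0$ with $r(o_w(\omega)+n\delta)<w(h)$, and choose $0<\varepsilon<\delta/(np)$. Take $x$ as in Lemma 2.2, and set $b=\omega/\operatorname{dlog}x$. Extend $w$ to $K_1=K(\rho)$, where $\rho$ is a variable of value $\delta$. Let $\mathfrak n$ be the maximal ideal of its valuation ring.

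*Step 1: Taylor series converge.* Since $K/k(x)$ is separable, there is a Taylor homomorphism $\tau\colon K\to K_1[[\xi_1,\dots,\xi_n]]$ with $\tau(x_i)=X_i:=x_i(1+\rho\xi_i)$. It is $K^q$-linear modulo $(\xi_1^q,\dots,\xi_n^q)$. Given a multi-index $\beta\neq0$, choose $q$ with $|\beta|<q\le p|\beta|$. The coefficient of $\xi^\beta$ in $\tau(f)$ is then $\rho^{|\beta|}\sum_\alpha\binom\alpha\beta f_\alpha^qx^\alpha$. By Lemma 2.2, its value is at least $w(f)+(\delta-np\varepsilon)|\beta|$. So, for $f\ne0$, the coefficients of $\tau(f)/f-1$ lie in $\mathfrak n$ and tend to zero.

*Step 2: Truncation.* Write $K=k(x,y)$. Let $P(x,y)=0$ be the irreducible relation, so that $P_y(x,y)\ne0$. Fix finitely many polynomials $Q$ such that $b$, $h$, and the nonzero generators of $A$ are quotients of the nonzero elements $Q(x,y)$.

Choose $c\in K_1^\times$ of large value, and then a sufficiently long truncation $Y\in K_1[\xi]$ of $\tau(y)$. By Step 1, the following polynomials in $\xi$ and a new variable $Z$ have all their coefficients in $\mathfrak n$:
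$$\frac{P(X,Y+cZ)}{c\,P_y(x,y)}-Z,\qquad \frac{Q(X,Y+cZ)}{Q(x,y)}-1.\tag{2.4.1}$$
Indeed, this holds with $\tau(y)$ in place of $Y$, and it persists under small perturbations. The elements $\rho$ and $h/(b\rho^n)^r$ also lie in $\mathfrak n$.

*Step 3: Changing the valuation.* These finitely many elements of $\mathfrak n$, together with $A$, lie in a finitely generated subring of the valuation ring with fraction field $K_1$. Let $w_1$ be a divisorial valuation with the same center on that subring. Let $w_2$ be its Gauss extension to $K_1(\xi)$ with $w_2(\xi_i)=0$.

By (2.4.1) and Hensel's lemma, $P(X,Y+cz)=0$ for some $z$ of positive value in the completion of $K_1(\xi)$. Define an embedding $\iota$ of $K$ in this completion by $x\mapsto X$ and $y\mapsto Y+cz$. Set $w'=w_2\circ\iota$. By (2.4.1), $w'$ agrees with $w_1$ on $b$ and $h$, and has the same center on $A$. It is the restriction of a divisorial valuation of the finite extension $K_1(\xi,z)$, so it is divisorial or trivial.

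*Step 4: The estimate.* The derivations $\partial/\partial\xi_j$ extend to the completion and do not decrease $w_2$. For any $p$-basis $x'$ of $K$, the chain rule gives
$$\det\Big(\frac{\partial\iota(x_i')/\partial\xi_j}{\iota(x'_i)}\Big)=\iota\Big(\frac{\operatorname{dlog}x'}{\operatorname{dlog}x}\Big)\cdot\frac{\rho^n}{\prod_i(1+\rho\xi_i)}.$$
The left side has nonnegative value. Hence $o_{w'}(\omega)\le w_1(b\rho^n)<w_1(h)/r=w'(h)/r$. In particular, $w'$ is nontrivial. ∎

## 3. Cartier Stable Ideals

This section contains our substitute for finite generation. The ring $A$ below is not assumed to be noetherian.

**Theorem 3.1.** *Let $L$ be a function field of transcendence degree $\ell$, let $\Omega\neq0$ be a top form, and put $\phi=\phi_\Omega$. Let $A\subset L$ be a $k$-algebra with fraction field $L$, let $I\neq0$ be an ideal, and let $F(f)=\sup\{m\mid f\in I^m\}$. Assume that:*

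- *(i) $\phi(I^m)\subset I^{\lceil m/p\rceil}$ for all $m\ge0$;*
- *(ii) $F(f^m)=O(m)$ for each $0\ne f\in A$;*
- *(iii) $o_W(\Omega)\ge0$ for every valuation $W$ of $L$ that is nonnegative on $A$.*

*Then $\operatorname{gr}_IA$ has a minimal prime at which its localization is a function field of transcendence degree $\ell$.*

*Proof.* Let $G(f)=\lim F(f^m)/m$. We have $G\geq F$, $G(fg)\ge G(f)+G(g)$, and $G(f^m)=mG(f)$. Moreover, $G(f)$ is finite for $f\neq0$.

Call $J=\operatorname{dlog}x/\Omega$ a *Jacobian*, where $x$ is any $p$-basis of $L$. Then $\phi(J)=J$, so $Jf=\phi^e(Jf\cdot f^{q-1})$ for all $f$. Using (i) and letting $e\to\infty$, we obtain
$$F(Jf)\ge G(f)\qquad\text{whenever }f,Jf\in A.\tag{3.1.1}$$

*Step 1: There is $0\ne c\in A$ such that, for every nonzero prime $Q$ with $c\notin Q$, some $f\in Q$ and some Jacobian $J$ satisfy $Jf\in A\setminus Q$.*

Choose a finitely generated $A_0\subset A$ with fraction field $L$. Choose $c\in A_0$ such that $A_0[1/c]$ is smooth and $\Omega$ generates its top forms. The prime $Q\cap A_0$ is nonzero. As $k$ is perfect, there are étale coordinates $x_1,\dots,x_\ell\in A_0$ at this prime with $x_1\in Q$. Take the corresponding $J$, and $f=c^jx_1\cdots x_\ell$ with $j\gg0$.

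*Step 2: With $\varepsilon=1/3$, there is $0\ne d\in cA$ such that*
$$F(dh)\ge G(d)+G(h)-\varepsilon\qquad\text{for all }h\in A.\tag{3.1.2}$$

The semivaluations $W\colon A\to[0,\infty]$ with $W\ge F$ form a compact space. On it, $\min_WW(f)=G(f)$ for every $f$, by the spectral radius formula [Ber, Theorem 1.3.1]. By Zorn's lemma, there is a minimal closed subset $\Sigma$ on which all these minima are attained.

Choose $W_1\in\Sigma$ with $W_1(c)=G(c)<\infty$. There are a Jacobian $J$ and $f\neq0$ with $f,Jf\in A$ such that $W_1$ lies in the open set
$$U=\{W\mid W(Jf)<W(f)+\varepsilon\}.$$
This follows from (iii) if $W_1$ has zero kernel, and from Step 1 otherwise. Replacing $f$ by $cf$, we may assume that $Jf\in cA$. Note that $W(Jf)$ is finite on $U$.

By the minimality of $\Sigma$, there are $0\neq g\in A$ and $\delta>0$ with $W(g)\ge G(g)+\delta$ on $\Sigma\setminus U$. Choose $W_0\in\Sigma$ with $W_0(g)=G(g)$. Then $W_0\in U$. Put $b=g^mf$ and $d=Jb$ with $m\gg0$, and let $W\in\Sigma$ attain $G(b)$.

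- If $W\in U$, then $G(d)\le W(d)<G(b)+\varepsilon$.
- If $W\notin U$, then $G(b)\ge m(G(g)+\delta)\ge W_0(d)\ge G(d)$.

In both cases, (3.1.1) gives $F(dh)\ge G(bh)\ge G(d)+G(h)-\varepsilon$.

*Step 3: The ring $(\operatorname{gr}_IA)[1/\operatorname{in}(d)]$ is nonzero and reduced.*

A real number all of whose positive multiples lie in $\mathbb Z+[0,\varepsilon]$ is an integer. By (3.1.2), $mG(d)-\varepsilon\le F(d^m)\le mG(d)$ for all $m\geq1$. So $G(d)\in\mathbb Z$ and $F(d^m)=mG(d)$. In particular, $\operatorname{in}(d)$ is not nilpotent.

Define
$$F_d(h)=\sup_m\big(F(d^mh)-mG(d)\big),\qquad G_d(h)=\sup_m\big(G(d^mh)-mG(d)\big).$$
Both sequences are nondecreasing, and $G_d(h^j)=jG_d(h)$. By (3.1.2), $G_d-\varepsilon\le F_d\le G_d$. Since $F_d$ takes values in $\mathbb Z\cup\{\infty\}$, the same remark gives $F_d=G_d$. Thus $F_d(h^j)=jF_d(h)$. If $\operatorname{in}(h)$ is nilpotent in the localization, it follows that $F_d(h)>F(h)$, so $\operatorname{in}(h)$ is zero there.

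*Step 4: Dimension.* Let $\mathfrak P$ be a minimal prime of $\operatorname{gr}_IA$ not containing $\operatorname{in}(d)$. The localization at $\mathfrak P$ is a field. Let $\mathcal S=\{g\neq0\mid\operatorname{in}(g)\notin\mathfrak P\}$, and set
$$W(h)=\sup_{g\in\mathcal S}\big(F(gh)-F(g)\big).$$
If this is finite and attained at $g$, then $gh\in\mathcal S$. Otherwise $\operatorname{in}(gh)$ would be killed by a homogeneous element outside $\mathfrak P$, which would increase the value. Conversely, if $g,gh\in\mathcal S$, then $g$ attains the supremum. Hence $W$ is an integer-valued semivaluation, and $W=F$ on $\mathcal S$.

Since $g\phi(h)=\phi(g^ph)$, condition (i) gives $pW(\phi h)\ge W(h)$. So the kernel $Q$ of $W$ is $\phi$-stable. It does not contain $c$, because it does not contain $d$. If $Q\ne0$, Step 1 yields $f\in Q$ with $Jf\notin Q$. This contradicts $Jf=\phi(Jf\cdot f^{p-1})$. Thus $W$ is a discrete valuation of $L$, and it is nontrivial because $I\neq0$.

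Its ring $V$ satisfies $\phi(V)\subset V$. If $b_i\in V$ form a basis of $L$ over $L^p$, then $h\mapsto(\phi(b_ih))_i$ embeds $F_*V$ in a finite free $V$-module. So $V$ is free of rank $p^\ell$ over $V^p$, and $[\kappa(W):\kappa(W)^p]=p^{\ell-1}$. Therefore $\kappa(W)$ has transcendence degree at least $\ell-1$, and $W$ is divisorial.

The natural map $\operatorname{gr}_IA\to\operatorname{gr}_WL=\kappa(W)[\pi^{\pm1}]$ has kernel $\mathfrak P$. Every element of $L^\times$ is a quotient of elements of $\mathcal S$. Hence $(\operatorname{gr}_IA)_{\mathfrak P}=\kappa(W)(\pi)$. ∎

## 4. Crossing of Log Canonical Places

**Setting 4.1.** Let $O$ be the local ring of a variety at a point $s$. Let $Y$ be a normal integral scheme, projective but not necessarily dominant over $O$, with function field $K$. Fix a top form $\omega$, and put $K_Y=\operatorname{div}\omega$. Let $\Delta$ be a $\mathbb Q$-divisor, not necessarily effective, such that $N:=-(K_Y+\Delta)$ is $\mathbb Q$-Cartier and nef.

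A valuation of $K$ is *on $Y$* if it is nonnegative on $O$. For such $w$, set
$$a(w):=o_w(\omega)+w(N).$$
For divisorial $w$, this is the log discrepancy. We assume that $(Y,\Delta)$ is sub-lc, that is, $a\ge0$ on divisorial valuations on $Y$. By Theorem 2.4, **$a(w)\ge0$ for every valuation $w$ on $Y$**. An *lc place* is a divisorial valuation on $Y$ with $a=0$.

We call $(Y,\Delta)$ *Calabi–Yau* if $-rN=\operatorname{div}h$ for some $r$ and $h$, which we then fix. With $\eta=\omega^r/h$, we have $ra(w)=o_w(\eta)$, so the crepant birational class is determined by $(K,\eta)$.

**Lemma 4.2** (Adjunction). *Let $v$ be an lc place of a Calabi–Yau $(Y,\Delta)$. Let $\nu$ be a divisorial valuation of $\kappa(v)$ that is nonnegative on $O$. Then some divisorial valuation $w$ on $Y$ has the same center as the composite of $v$ and $\nu$, and satisfies $o_w(\eta)=o_\nu(\operatorname{Res}_v\eta)$. In particular, $(\kappa(v),\operatorname{Res}_v\eta)$ is sub-lc.*

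*Proof.* Normalize $\nu$. Take a normal model over $Y$ on which $v$ is a divisor and the composite valuation is centered in codimension two. By resolution of excellent surfaces [Lip], we may assume that the local ring at this center is regular, with parameters $\pi,\pi'$ such that $\pi$ defines $v$ and the divisor of $\eta$ is supported on $\pi\pi'=0$. Let $w$ be given by blowing up the closed point. ∎

Residues need not have effective boundary. The next definition records what remains of effectivity.

**Definition 4.3** (Admissibility). We call $(Y,\Delta)$ *admissible* if there are a lattice $\Lambda$, an element $\sigma\in\Lambda$, and a graded $O$-subalgebra $R=\bigoplus R_\lambda T^\lambda\subset K[\Lambda]$ such that:

- (C1) The fraction field of $R$ is $K(\Lambda)$.
- (C2) $\phi_\omega(R_{p\lambda+(p-1)\sigma})\subset R_\lambda$ for all $\lambda$.
- (C3) $R_\lambda\subset H^0(Y,(1+|\lambda|)H)$ for some effective ample Cartier divisor $H$, where $|\cdot|$ is the $\ell^1$-norm in some basis.
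- (C4) There are $\lambda_0\in\Lambda$ and a Cartier divisor $H_0$ with the following property. For each rational $\varepsilon>0$, some multiple $m(N+\varepsilon H_0)$ is generated by sections lying in $R_{m(\sigma+\varepsilon\lambda_0)}$.

In the Calabi–Yau case we require $h\in R_{r\sigma}$, which gives (C4) with $\lambda_0=0$ and $H_0=0$. Admissibility passes to crepant pullbacks and, in the Calabi–Yau case, to any normal projective model.

**Proposition 4.4.**

- *(a) If $\Delta\ge0$, then $(Y,\Delta)$ is admissible.*
- *(b) If $(Y,\Delta)$ is admissible and Calabi–Yau, then so is its residue along any lc place.*

*Proof.* (a) Choose $H$ whose support contains those of $K_Y$ and $\Delta$. Let $\Lambda$ be generated by the components of $H$, and set $R_\lambda=H^0(Y,\lambda)$ and $\sigma=-K_Y$. Conditions (C1) and (C3) are clear. Condition (C2) holds because $C$ preserves regular forms. For (C4), take $\lambda_0=H_0=H$. Then $N+\varepsilon H$ is ample and $N\le\sigma$. The last inequality also gives $h\in R_{r\sigma}$ in the Calabi–Yau case.

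(b) Let $v=\operatorname{ord}_E$ be the place, with $E$ on a normal projective model over $Y$. Let $\pi$ be a uniformizer and $o=o_v(\omega)$, so that $v(h)=ro$. Set
$$\omega'=\operatorname{Res}_v(\pi^{-o}\omega),\qquad \sigma'=(\sigma,o),\qquad R'_{(\lambda,i)}=\{\overline{f\pi^{-i}}\mid f\in R_\lambda,\ v(f)\ge i\}\subset\kappa(v).$$
Taking initial forms gives (C1). Condition (C2) follows from (2.1.1) and the fact that $C$ commutes with residues. The class $h'$ of $h\pi^{-ro}$ lies in $R'_{r\sigma'}$, and $\operatorname{Res}_v\eta=\omega'^r/h'$. Finally, the poles of $f\pi^{-i}$ are bounded by $(1+|\lambda|+|i|)H'$, for a fixed effective ample $H'$ not containing $E$. Restricting to the normalization of $E$ gives (C3). ∎

**Lemma 4.5** (Izumi's inequality). *Suppose that $H^0(Y,\mathcal O_Y)$ is local. Let $v$ be a divisorial valuation on $Y$. Let $v_*$ be a divisorial or trivial valuation centered in the fiber over $s$. Then there are constants $c,c'>0$ with $v(f)\le c\,v_*(f)+c'm$ for all $0\ne f\in H^0(Y,mH)$.*

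*Proof.* Localize $\bigoplus_mH^0(Y,mH)$ at its homogeneous maximal ideal $\mathfrak M$. The result is an excellent normal local domain. For $j\gg0$, the functions $v+jm$ and $v_*+jm$ define divisorial valuations that are nonnegative on it, and the second is centered at $\mathfrak M$.

On such a ring, any two divisorial valuations centered at $\mathfrak M$ are bounded by multiples of each other [Ree]. It remains to bound the first valuation by one centered at $\mathfrak M$. Take a regular alteration [dJ] on which an extension of it is the order along a prime divisor. That order is at most the order at any point of the divisor, and we choose a point over $\mathfrak M$. ∎

**Notation 4.6.** Suppose that $(Y,\Delta)$ is admissible and $H^0(Y,\mathcal O_Y)$ is local. Let $v_0,v_1$ be normalized lc places, and put $o_i=o_{v_i}(\omega)=-v_i(N)$. Let $M=\Lambda\oplus\mathbb Z^2$, with new variables $t_0,t_1$, and let $L=K(M)$. Let $V_i$ be the Gauss extension of $v_i$ with $V_i(T^\lambda)=0$ and $V_i(t_j)=\delta_{ij}$. Set
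$$\mathcal R=\{f\in R[t_0^{\pm1},t_1^{\pm1}]\mid V_0(f)\geq0,\ V_1(f)\ge0\},\qquad I=(t_0,t_1)\subset\mathcal R,$$
$$\Omega=T^\sigma t_0^{-o_0}t_1^{-o_1}\,\omega\wedge\operatorname{dlog}M.$$
By Lemma 2.3, $o_{V_i}(\Omega)=0$.

**Lemma 4.7.** *The triple $(\mathcal R,I,\Omega)$ satisfies the hypotheses of Theorem 3.1. Moreover, if $W$ is a valuation of $L$ that is nonnegative on $\mathcal R$, and $w=W|_K$, then*
$$o_W(\Omega)\ge o_W(\omega\wedge\operatorname{dlog}M)+w(N)\ge a(w)\ge0.\tag{4.7.1}$$

*Proof.* (i) By (C2), $\phi_\Omega$ preserves $R[t_0^{\pm1},t_1^{\pm1}]$. By (2.1.1), $pV_i(\phi_\Omega f)\ge V_i(f)$. So $\phi_\Omega$ maps $t_0^it_1^j\mathcal R$ into $t_0^{\lceil i/p\rceil}t_1^{\lceil j/p\rceil}\mathcal R$.

(ii) By (C3) and Lemma 4.5, we have $v_0(g)+v_1(g)\le c\,v_*(g)+c'(1+|\lambda|)$ for $0\neq g\in R_\lambda$, with suitable $v_*,c,c'$. Let $V_*$ be the Gauss extension of $c\,v_*$ with $V_*(T^\lambda)=0$ and $V_*(t_0)=V_*(t_1)=1$. On the part of $I^j$ of $\Lambda$-degree $\lambda$, we get $V_*\ge j-c'(1+|\lambda|)$. The degrees occurring in $f^m$ are $O(m)$. So $f^m\in I^j$ forces $j\le mV_*(f)+O(m)$.

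(iii) Put $\theta(\lambda)=W(T^\lambda)$ and $\alpha_i=W(t_i)\ge0$. For $0\ne f\in R_\lambda$, the element $fT^\lambda t_0^{-v_0(f)}t_1^{-v_1(f)}$ lies in $\mathcal R$. Thus
$$w(f)+\theta(\lambda)\ge\alpha_0v_0(f)+\alpha_1v_1(f).$$
Apply this to the generators in (C4), choosing one that minimizes $w$. Dividing by $m$ and letting $\varepsilon\to0$ gives $\theta(\sigma)-\alpha_0o_0-\alpha_1o_1\ge w(N)$. This is the first inequality of (4.7.1). The others follow from Lemma 2.3 and Setting 4.1. ∎

**Theorem 4.8** (Crossing). *With Notation 4.6, there is a two-dimensional regular local ring $D$, essentially of finite type over $k$, with $\mathcal R\subset D\subset L$ and regular parameters $t_0,t_1$, such that:*

- *(a) $D$ has the same completion as $\mathcal R_P$, where $P=\mathfrak m_D\cap\mathcal R$.*
- *(b) $\operatorname{ord}_{t_i}=V_i$.*
- *(c) $\Omega$ generates the top forms on $D$ with logarithmic poles along $t_0t_1=0$. In the Calabi–Yau case, $\eta\wedge(\operatorname{dlog}M)^r$ generates their $r$-th power.*
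- *(d) For coprime $\alpha_0,\alpha_1\in\mathbb N$, let $W_\alpha$ be the monomial valuation of $D$ with $W_\alpha(t_i)=\alpha_i$. It is a Gauss extension of $w_\alpha:=W_\alpha|_K$, and $w_\alpha$ is either trivial or an lc place.*

*Proof.* Let $\ell$ be the transcendence degree of $L$. The ideal $t_0\mathcal R$ is the center of $V_0$, so it is prime and does not contain $t_1$. Hence $t_0,t_1$ is a regular sequence, and $\operatorname{gr}_I\mathcal R=(\mathcal R/I)[t_0,t_1]$. By Theorem 3.1, there is a prime $P\supset I$ such that $\kappa:=\mathcal R_P/I\mathcal R_P$ is a function field of transcendence degree $\ell-2$. The completion $\widehat{\mathcal R}$ of $\mathcal R_P$ has graded ring $\kappa[t_0,t_1]$. So it is a noetherian regular local ring of dimension two.

Lift a separating transcendence basis of $\kappa$ to a tuple $y$ in $\mathcal R_P$. Then $y,t_0,t_1$ are algebraically independent in $\widehat{\mathcal R}$. A proper quotient of a domain of finite transcendence degree has smaller transcendence degree. Therefore $\mathcal R_P\to\widehat{\mathcal R}$ is injective. For the same reason, $\mathcal R_P/(t_i)\to\widehat{\mathcal R}/(t_i)$ is injective, so $\operatorname{ord}_{t_i}$ restricts to $V_i$ on $L$.

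Let $D_0=k(y)[t_0,t_1]_{(t_0,t_1)}$. Let $D$ be the localization of the normalization of $D_0$ in $L$ at the center of $\widehat{\mathcal R}$. By excellence, $\widehat D$ is a normal domain. Both $\widehat D$ and $\widehat{\mathcal R}$ are finite over $\widehat D_0$, so $\widehat D\subset\widehat{\mathcal R}$ and $\widehat{\mathcal R}\cap L=\widehat D\cap L=D$. Thus $\mathcal R_P\subset D$, and $\widehat D=\widehat{\mathcal R}$ by Nakayama's lemma. This proves (a) and (b).

By hypothesis (i), $\phi_\Omega$ extends continuously to $\widehat{\mathcal R}$. It therefore preserves $\widehat{\mathcal R}\cap L=D$. By duality for Frobenius, this means that $\Omega$ has no zeros on $\operatorname{Spec}D$. Hence $J=\operatorname{dlog}(y,t_0,t_1)/\Omega$ has no poles away from $t_0t_1=0$. Also, $V_i(J)=-o_{V_i}(\Omega)=0$. So $J\in D$. For $W=W_{(1,1)}$, inequality (4.7.1) gives $-W(J)=o_W(\Omega)\ge0$, and $J$ is a unit.

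In the Calabi–Yau case, $\eta\wedge(\operatorname{dlog}M)^r=\Omega^r/\tilde h$, where $\tilde h=hT^{r\sigma}t_0^{-ro_0}t_1^{-ro_1}\in\mathcal R$. By Lemma 2.3, $-W(\tilde h)\ge o_{W|_K}(\eta)\ge0$, so $\tilde h$ is a unit. This proves (c).

By (c), $o_{W_\alpha}(\Omega)=0$. So (4.7.1) is a chain of equalities for $W_\alpha$, and (d) follows from Lemma 2.3. ∎

## 5. Sources and Linking

### 5.1. Connectedness

**Definition 5.1.** We say that $(Y,\Delta)$ is birationally a *$\mathbb P^1$-link* if $K=K'(z)$, for a subfield $K'$ containing the image of $O$ and a variable $z$, and the following hold:

- the crepant boundary on $\mathbb P^1_{K'}$ is $0+\infty$;
- up to scaling, $\operatorname{ord}_0$ and $\operatorname{ord}_\infty$ are the only lc places.

In the Calabi–Yau case, we then have $\eta=\eta'\wedge(\operatorname{dlog}z)^r$, and both residues equal $(K',\eta')$.

**Proposition 5.2** (Dichotomy). *With Notation 4.6, one of the following holds.*

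- *(a) There is a chain $\Gamma$ of projective lines over a field, with an $O$-morphism $\Gamma\to Y$. It sends the generic points, the nodes, and two marked points of $\Gamma$ to generic points of lc centers. The marked points land in the centers of $v_0$ and $v_1$, respectively.*
- *(b) $(Y,\Delta)$ is birationally a $\mathbb P^1$-link, with $v_0=\operatorname{ord}_0$ and $v_1=\operatorname{ord}_\infty$.*

*Proof.* Suppose first that every $w_\alpha$ is nontrivial. Blow up $\operatorname{Spec}D$ repeatedly at the nodes of the total transform of $t_0t_1=0$, at least once, until the rational map to $Y$ is defined at all nodes. The exceptional chain $\Gamma$ then maps to $Y$. Mark the two points where it meets the strict transforms. The generic points, nodes, and marked points of $\Gamma$ are centers of valuations $W_\alpha$. So (a) holds by Theorem 4.8(d).

Suppose now that $W=W_\alpha$ is trivial on $K$. Then $\alpha_0,\alpha_1>0$, and $K':=K\cap D$ is a field containing the image of $O$. On homogeneous elements of $K[M]$, the value of $W$ depends only on the degree. Let $\mathcal U$ be the group of homogeneous elements that are units of $D$.

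*Claim 1: $K=K'(z)$ with $z\in\mathcal U\,t_0/t_1$.*

Let $0\neq f\in\mathcal R$ be homogeneous. Let $\mathfrak b$ be the ideal generated by the monomials in $t_0,t_1$ of weight at least $W(f)$. Then $f\in\mathfrak bD$. By Theorem 4.8(a), $gf\in\mathfrak b\mathcal R$ for some $g\notin P$, which we may take homogeneous. Write $gf=\sum g_{ij}t_0^it_1^j$, with monomials from $\mathfrak b$ and all terms homogeneous of the same degree. Each nonzero term has value $W(f)$. This forces $W(g_{ij})=0$, that is, $g_{ij}\in\mathcal U$.

Every element of $K$ is a quotient of homogeneous elements of $\mathcal R$ of the same degree. So $K$ is generated by the group $K^\times\cap\mathcal U\,t_0^{\mathbb Z}t_1^{\mathbb Z}$. The map $(v_0,v_1)$ from this group to $\mathbb Z^2$ has kernel $K'^\times$. Its image lies on the line $\alpha_0i+\alpha_1j=0$, so it is cyclic. Hence $K=K'(z)$, where $v_0,v_1$ are trivial on $K'$ and $v_0(z)>0>v_1(z)$. As they are normalized, $v_0=\operatorname{ord}_0$ and $v_1=\operatorname{ord}_\infty$, and the claim follows.

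*Claim 2: The crepant boundary on $\mathbb P^1_{K'}$ is $0+\infty$.*

Let $x\neq0,\infty$ be a closed point, with minimal polynomial $Q$. The element $t_1^{\deg Q}Q(z)\in\mathfrak m_D$ is divisible by neither $t_0$ nor $t_1$. A prime factor of it gives a valuation $W'$ with $o_{W'}(\Omega)=1$, whose restriction to $K$ is a positive integer multiple of $\operatorname{ord}_x$. By (4.7.1), $a(\operatorname{ord}_x)\le1$. So the crepant boundary is at least $0+\infty$. Its degree is $2-\deg N|_{\mathbb P^1_{K'}}\le2$, which proves the claim.

If there is no other lc place, we have (b). Otherwise, a third lc place $v_2$ is nontrivial on $K'$ by Claim 2. So it restricts to a multiple of a normalized divisorial valuation $\mu$, with valuation ring $O_\mu$.

The function $a$ does not depend on $\omega$, so we may take $\omega=\omega'\wedge\operatorname{dlog}z$. Blow up $\mathbb P^1_{O_\mu}$ until it maps to $Y$. The pullback of $N$ is nef, and it is vertical by Claim 2. By Zariski's lemma, it is $c$ times the special fiber for some $c\in\mathbb Q$. By Lemma 2.3, any divisorial $w$ extending a multiple $j\mu$, with $j>0$, satisfies
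$$a(w)\ge j\big(o_\mu(\omega')+c\big),$$
with equality for Gauss extensions. Taking $w=v_2$ shows that $o_\mu(\omega')+c\le0$. Since $a\geq0$, all divisorial Gauss extensions of $\mu$ are lc places.

These include the special fiber of $\mathbb P^1_{O_\mu}$, and all divisors obtained by blowing up nodes of its union with the sections $0$ and $\infty$. The argument of the first paragraph now gives (a). ∎

**Theorem 5.3.** *Let $f\colon X\to S$ be a contraction, and let $(X,\Delta)$ be lc with $-(K_X+\Delta)$ nef over $S$. Suppose that $\operatorname{Nklt}(X,\Delta)\cap f^{-1}(s)$ is disconnected. Then it has two connected components. Moreover, $(X,\Delta)$ is birationally a $\mathbb P^1$-link over the local ring of an étale neighborhood of $s$ with the same residue field.*

*Proof.* Choose points in two different components, and lc centers $Z_0,Z_1$ through them. A connected proper scheme over a henselian local ring has connected closed fiber. So, after passing to such an étale neighborhood and replacing each $Z_i$ by a component of its preimage, we may assume that each $Z_i\cap f^{-1}(s)$ is connected. Apply Propositions 4.4 and 5.2 over $O=\mathcal O_{S,s}$, to places with centers $Z_0$ and $Z_1$.

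Suppose that (a) holds. After extending the ground field of $\Gamma$, lift it to $X\times_OO^h$, where $O^h$ is the henselization. The closure of its image is connected, so it has connected closed fiber. That fiber lies in $\operatorname{Nklt}(X,\Delta)$ and meets both $Z_0$ and $Z_1$, a contradiction. So (b) holds, and $Z_0,Z_1$ are the only lc centers. ∎

### 5.2. Sources

**Definition 5.4.** Let $(Y,\Delta)$ be Calabi–Yau. Take the residue of $(K,\eta)$ along an lc place centered over $s$. Then keep taking residues along lc places, now over $\kappa(s)$, until none is left. The result is a *source over $s$*. If $Y$ lies over $s$ and has no lc places, it is its own source.

The process stops because the transcendence degree drops at each step.

**Theorem 5.5.** *Let $(Y,\Delta)$ be admissible and Calabi–Yau, with $H^0(Y,\mathcal O_Y)$ local. Then any two sources over $s$ are isomorphic over $\kappa(s)$, by an isomorphism preserving the residue pluriforms. In particular, they are crepant birational.*

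*Proof.* We first show that, over $\kappa(s)$, a source of the product of a sub-lc $(K',\eta')$ with a torus is a source of $(K',\eta')$. By Lemma 2.3, the product is sub-lc, and each of its residues is the product of a torus with either $(K',\eta')$ or a residue of $(K',\eta')$. A product with a nontrivial torus always has lc places. The assertion follows by induction on the transcendence degree.

Now argue by induction on the transcendence degree of $K$. Suppose that two sources begin with $v_0$ and $v_1$. By Proposition 4.4(b) and induction, each $(\kappa(v_i),\operatorname{Res}_{v_i}\eta)$ has a unique source.

Take $D$ as in Theorem 4.8. By part (c), the two iterated residues of $\eta\wedge(\operatorname{dlog}M)^r$ along $t_0,t_1$ give the same pluriform $\eta_\kappa$ on $\kappa=D/\mathfrak m_D$. Since $O$ maps into $D$, these residues are taken over $\kappa(s)$. So a source of $(\kappa,\eta_\kappa)$ is a source of both $\kappa(V_0)$ and $\kappa(V_1)$. By Lemma 2.3, $\kappa(V_i)$ is the product of $\kappa(v_i)$ with a torus. Hence $\kappa(v_0)$ and $\kappa(v_1)$ have a common source. ∎

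**Corollary 5.6** (Galois property). *In part (b) of the Main Theorem, let $K_s$ be the source. Then the separable closure $\kappa'$ of $\kappa(s)$ in $K_s$ is Galois over $\kappa(s)$.*

*Proof.* Let $O\to O'$ be finite, étale, and local, with residue field $\kappa'$. Then $X\times_OO'$ is normal and connected. Étale base change preserves log discrepancies and residues. So every field factor of $K_s\otimes_{\kappa(s)}\kappa'$ is a source of $X\times_OO'$. One factor is $K_s$ itself. By Theorem 5.5, $\kappa'$ is therefore separably closed in every factor. Thus $\kappa'\otimes_{\kappa(s)}\kappa'$ is a product of copies of $\kappa'$. ∎

### 5.3. Linking

Let $(Y,\Delta)$ be as in Theorem 5.5, and suppose that it is snc at the generic point of each lc center. Iterated residues make the normalization of each lc center $W$ an admissible Calabi–Yau sub-pair. By Lemma 4.2 and the snc hypothesis, the images of its lc centers are exactly the lc centers of $Y$ properly contained in $W$.

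Two minimal lc centers over $s$ are *directly $\mathbb P^1$-linked* if they are the centers of $0$ and $\infty$ on some $W$ that is birationally a $\mathbb P^1$-link. Here $W$ is an lc center over $s$, or $Y$ itself. Being *$\mathbb P^1$-linked* is the equivalence relation that this generates.

**Theorem 5.7.** *In this setting:*

- *(a) The minimal lc centers over $s$ are $\mathbb P^1$-linked and represent the source.*
- *(b) An lc center over $s$ whose dimension is one more than theirs contains at most two of them.*

*In particular, suppose that there are lc centers and that all lie over $s$. Then the dual complex of $\Delta^{=1}$ is a connected pseudomanifold with boundary, unless $(Y,\Delta)$ is birationally a $\mathbb P^1$-link.*

*Proof.* Let $W$ be $Y$ or an lc center over $s$. We show by induction on $\dim W$ that any two minimal lc centers $Z\neq Z'$ over $s$ contained in $W$ are linked. Apply Proposition 5.2 on the normalization of $W$, to places centered at $Z$ and $Z'$.

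In case (b), they are directly linked. In case (a), we obtain a sequence $Z=W_0,W_1,\dots,W_m=Z'$ of lc centers over $s$. They are properly contained in $W$, and consecutive ones are nested. Choose a minimal lc center in each $W_j$. Consecutive choices lie in a common $W_j$, so they are linked by induction.

Blowing up a minimal center $Z$ gives an lc place whose residue is the product of $Z$ with a torus. So $Z$ represents the source.

If $\dim W=\dim Z+1$, then every $W_j$ is minimal, and case (a) would give $Z=Z'$. So case (b) holds, and $W$ contains exactly two minimal centers.

For the last assertion, we have shown that the dual complex is pure, connected in codimension one, and non-branching. It can be disconnected only if a direct link has $W=Y$. ∎

**Corollary 5.8** (Essential skeleta). *Let $O$ be the local ring of a smooth curve at a closed point. Let $Y$ be regular, flat, and projective over $O$, with $H^0(Y,\mathcal O_Y)=O$ and snc reduced special fiber. Suppose that its generic fiber has torsion canonical class. Let $\Delta$ be the vertical $\mathbb Q$-divisor with $K_Y+\Delta\sim_{\mathbb Q}0$ and largest coefficient $1$. Then the essential skeleton, that is, the dual complex of $\Delta^{=1}$, is a connected pseudomanifold with boundary.*

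*Proof.* All lc places are vertical, so $(Y,\Delta)$ is not a link. It remains to check admissibility.

Take $H,\Lambda,\sigma$ as in Proposition 4.4(a), with $H$ containing the special fiber. Let $R_\lambda$ consist of the $f$ with $\operatorname{div}f+\lambda\ge0$ along every prime divisor that is not a negative component of $\Delta$. Only (C3) needs a new argument.

Let $t$ be a uniformizer of $O$. Given $0\neq f\in R_\lambda$, let $j\ge0$ be minimal with $t^jf\in H^0(Y,|\lambda|H)$. If $j>0$, then some negative component $E$ has $\operatorname{ord}_E(t^jf)<\operatorname{ord}_E(t)$. Let $v$ be the order along a component of coefficient $1$. Lemma 4.5, with $v_*=\operatorname{ord}_E$, gives $v(t^jf)=O(1+|\lambda|)$. Since $v(f)\ge-|\lambda|$, we get $j=O(1+|\lambda|)$. So (C3) holds for a multiple of $H$. ∎

## 6. Log Canonical Centers of $F$-Pure Pairs

We first record the local structure of lc centers in general, and then specialize to the setting of [CF].

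**Corollary 6.1.** *Let $(X,\Delta)$ be an lc pair. Then any intersection of two lc centers is a union of lc centers. If $x\in\operatorname{Nklt}(X,\Delta)$, there is a unique smallest lc center through $x$, and it is geometrically unibranch at $x$.*

*Proof.* Let $x\in Z_0\cap Z_1$. Apply Theorem 4.8 to $Y=\operatorname{Spec}\mathcal O_{X,x}$ and places with centers $Z_0,Z_1$. The ideals of both $Z_0$ and $Z_1$ map into $\mathfrak m_D$. So $w_{(1,1)}$ is an lc place whose center passes through $x$ and lies in $Z_0\cap Z_1$. This gives the first assertion and the existence of a smallest center $Z$.

Suppose that $Z$ had two branches at $x$ on an étale neighborhood. Both would be lc centers. Their intersection would then yield an lc center of $X$ through $x$ that is smaller than $Z$. ∎

**Corollary 6.2.** *Let $(X,\Delta)$ be a sharply $F$-pure pair with $K_X+\Delta$ $\mathbb Q$-Cartier.*

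- *(a) The smallest lc center through a point is normal at that point.*
- *(b) The source $K_x$ of an lc center with generic point $x$ is separable over $\kappa(x)$. So the algebraic closure of $\kappa(x)$ in $K_x$ is Galois over $\kappa(x)$.*

*Proof.* Locally, $\Delta\le\Delta_\phi$ for a surjective $\phi\colon F^e_*\mathcal O_X\to\mathcal O_X$. Both pairs are lc, and every lc place of $\Delta$ is an lc place of $\Delta_\phi$. Such a place $v$ satisfies $\phi(\mathcal O_v)\subset\mathcal O_v$ and $\phi(\mathfrak m_v)\subset\mathfrak m_v$, by (2.1.1). So its center is a center of $F$-purity; compare [Sch].

(a) The center is $F$-pure, hence weakly normal [BK, Proposition 1.2.5]. It is also the smallest center through each of its points that specializes to the given one. By Corollary 6.1, its normalization is a universal homeomorphism over the local ring at that point. It is therefore an isomorphism there.

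(b) Since $x$ is the center of an lc place of both pairs, $\Delta=\Delta_\phi$ at $x$. The map $\phi$ corresponds to the pluriform $\eta$. The map it induces on $\kappa(v)$ corresponds to $\operatorname{Res}_v\eta$, because $C$ commutes with residues. Iterating, we obtain a $q^{-1}$-linear map on $K_x$ that extends the nonzero map induced by $\phi$ on $\kappa(x)$. An extension of $F$-finite fields along which a nonzero $q^{-1}$-linear map extends is separable [CF, Corollary 2.2]. Now apply Corollary 5.6. ∎

**Example 6.3** (Centers of $F$-purity are not linked). Let $A$ be an ordinary abelian surface over an algebraically closed field of characteristic $2$, and let $X=A/\{\pm1\}$. The Frobenius splitting of $A$ is unique, so it descends to a splitting $\phi$ of $X$ with $\Delta_\phi=0$.

The singularities of $X$ are four rational double points [Kat], so $X$ has no lc centers. The cover $A\to X$ is quasi-étale, and its trace is not surjective at these points. Hence they are not strongly $F$-regular [CST]. They are thus four isolated centers of $F$-purity, created by wild ramification. So the analogue of Theorem 5.3 for centers of $F$-purity is false.

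**Question 6.4.** Does Theorem 4.8 hold in mixed characteristic? Our proof uses the Cartier operator throughout.
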